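\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution for generic scalar fields]{Scalar fields on the line: A convexity principle and generic soliton resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large time behavior of finite energy solutions of $\phi_{tt}-\phi_{xx}+W'(\phi)=0$, where $W\geq 0$ has finitely many nondegenerate zeros. The nonlinearity may have any degree larger than one, so it can be of long range. We first show that a potential for the energy-momentum tensor is convex up to a sublinear error. This gives asymptotic velocities for every solution, in particular for the $\phi^4$ model. We then prove soliton resolution for Baire generic $W$, in spaces defined by the degree of the nonlinearity at the vacua. Every finite energy solution is a finite sum of kinks with convergent velocities, plus a remainder which tends to zero uniformly as $t\to\infty$. No smallness, symmetry, weight or spectral condition is required. The method also applies in the presence of a compactly supported external potential.
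\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Low degree nonlinearities and kinks}
Consider the scalar field equation
\begin{equation}\label{eq}
\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad \phi:\R\times\R\to\R,
\end{equation}
with conserved energy
\[
E(\phi)=\int e\,dx,\qquad e:=\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi).
\]
Here $W\geq0$, and the zeros of $W$ are called \emph{vacua}. The standard example is the $\phi^4$ model $W=\frac14(1-\phi^2)^2$. By a \emph{kink} we mean any nonconstant stationary solution $Q$ of finite energy. It satisfies $(Q')^2=2W(Q)$, is strictly increasing or decreasing, and joins two adjacent vacua. For $|v|<1$ it gives rise to the traveling wave $Q\big((x-vt)/\sqrt{1-v^2}\big)$.

A perturbation of a kink solves a Klein--Gordon equation with a potential and, in general, a quadratic nonlinearity. Germain, Hani and Walsh \cite{GHW} proposed a systematic study of dispersive equations with these two features, with the stability of bound states and traveling waves as one motivation. They asked for the asymptotic behavior of solutions when the degree of the nonlinearity is too low for linear decay estimates to suffice. Equation \eqref{eq} is a severe instance, since free waves decay only like $t^{-1/2}$. Beyond the stability of one kink lies the problem of \emph{soliton resolution}: does every solution split into traveling kinks and a decaying remainder? The breathers of the sine-Gordon equation show that this fails for some $W$. That such a description should hold for generic equations is a conjecture put forward in particular by Komech \cite{Komech}.

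\subsection{State of the art}
The distorted Fourier approach of \cite{GHW} was developed by Pusateri and Soffer \cite{PS} in dimension three, and by Germain and Pusateri \cite{GP} for quadratic Klein--Gordon equations on the line. For kinks, the main obstacles are threshold resonances and internal modes of the linearized operator. Internal modes are usually treated under a Fermi golden rule, following Soffer and Weinstein \cite{SW}.

Kopylova and Komech \cite{KK} proved asymptotic stability under spectral assumptions, for localized perturbations, when $W$ is quadratic to high order at the vacua. Kowalczyk, Martel and Mu\~noz \cite{KMM} proved local asymptotic stability of the $\phi^4$ kink under odd perturbations, and Delort and Masmoudi \cite{DM} obtained long time decay estimates in that setting. A criterion for general perturbations, which excludes internal modes, is given in \cite{KMMV}. The sine-Gordon kink is treated in \cite{LS,CL}. Recently, Chen, Diebou, Kairzhan and Pusateri \cite{CDKP} described the small solutions of a model with an internal mode, a localized quadratic term and a quartic term.

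All these results are perturbative. For large data, resolution is known for the sine-Gordon equation in weighted spaces, by inverse scattering \cite{CLL}. For general $W$, kink-antikink pairs of minimal energy were classified in \cite{JKL}. Resolution or global attraction has also been proved for radial energy critical waves \cite{DKM}, and for Klein--Gordon equations with damping \cite{CMY} or with a nonlinearity concentrated at a point \cite{KomKom}. For \eqref{eq}, even the nonexistence of breathers is delicate; see \cite{BMW,Denzler} for perturbations of sine-Gordon, and \cite{GGSZ} for small breathers. We know of no nonintegrable equation \eqref{eq} with kinks for which the behavior of all finite energy solutions has been described.

\subsection{Coherent solutions}
Our argument has two independent parts.

The first part replaces dispersive estimates. Conservation of energy and momentum says that the energy-momentum tensor is, up to a rotation, the Hessian of a Lipschitz function $\Psi(t,x)$. This is the analog of Airy's stress function in plane elasticity; see \cite{Smyrnelis} for its use in the Allen--Cahn equation. We prove that on every segment of length $L$, the function $\Psi$ lies below its chord up to an error $O(L^{1-\delta})$. The reason is that a failure of convexity can be detected by touching $\Psi$ from above with a flat paraboloid, as in the theory of viscosity solutions. Near the contact point the energy is automatically small, so the equation is almost linear, and linear waves exert a nonnegative mean pressure.

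The errors are summable over dyadic scales. As a result, every limit $U$ of late space-time translates of a solution is \emph{coherent}: it has a velocity $v$ such that
\begin{equation}\label{coh}
\lim_{t\to\pm\infty}\int_{|x-vt|>\epsilon|t|}\Big(\tfrac12U_t^2+\tfrac12U_x^2+W(U)\Big)\,dx=0\qquad\text{for all }\epsilon>0 .
\end{equation}
This plays the role that the asymptotic velocity plays in $N$-body scattering \cite{Graf,Der}.

The second part shows that for generic $W$, coherent solutions are traveling waves. Suppose that a high derivative of $W$ jumps at the value $y$. Whenever the curve $\{U=y\}$ is tangent to a light ray, a singularity is emitted along that ray. We choose the jumps so that different emissions cannot cancel. A coherent solution does not radiate, and this forces $|U_t|\leq|U_x|$. A Liouville theorem then identifies $U$, and a category argument brings us back to potentials without jumps. Studying limits of translates through their lack of radiation is a familiar strategy \cite{KomKom,Tao,DKM}.

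\subsection{Assumptions on the potential $W$}
Fix a finite nonempty set $Z\subset\R$ of vacua, and let $d(y):=\operatorname{dist}(y,Z)$. We call $W\in C^2(\R)$ \emph{admissible} if the following hold.
\begin{itemize}
\item {\bf H1} $W=0$ on $Z$, $W>0$ elsewhere, and $m_\omega^2:=W''(\omega)>0$ for $\omega\in Z$.
\item {\bf H2} $\int_0^\infty\sqrt W=\int_{-\infty}^0\sqrt W=\infty$.
\item {\bf H3} There are $C$ and $\gamma\in(0,1]$ such that $|W''(\omega+u)-m_\omega^2|\leq C|u|^\gamma$ for $\omega\in Z$ and $|u|\leq1$.
\end{itemize}
The nonlinearity at a vacuum is $\mathcal N_\omega(u):=W'(\omega+u)-m_\omega^2u$. Fix $r_0>0$ smaller than the distance between any two vacua. For a degree $1<p\leq\infty$, let $\WW_p$ be the set of admissible $W\in C^\infty(\R\setminus Z)$ such that
\begin{equation}\label{seminorms}
\sup_{0<|u|\leq r_0}|u|^{k-q}\,|\mathcal N_\omega^{(k)}(u)|<\infty\qquad\text{for all }\omega\in Z,\ k\geq0,\ 1<q<p .
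\end{equation}
Its topology is given by the seminorms \eqref{seminorms}, the seminorms $|W''(\omega)|$, and the $C^k$ norms on compact subsets of $\R\setminus Z$. It is a $G_\delta$ subset of a Fr\'echet space, hence a Baire space. Thus its \emph{residual} subsets, those containing a countable intersection of dense open sets, are dense.

The space $\WW_2$ contains every smooth admissible potential, such as that of the $\phi^4$ model. The space $\WW_3$ contains the smooth potentials with cubic nonlinearities. The space $\WW_\infty$ consists of the smooth admissible potentials which are quadratic to infinite order at the vacua, with the usual $C^\infty$ topology.

\subsection{Obtained results: Asymptotic velocities}
Our first theorem involves no genericity.

\begin{theorem}\label{thm:velocity}
Let $W$ be admissible and let $\phi$ be a finite energy solution of \eqref{eq}.
\begin{enumerate}
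\item[(i)] As $t\to\infty$, the measures $t\,e(t,tv)\,dv$ converge weakly to a measure $\mu$ on $[-1,1]$ of mass $E(\phi)$.
\item[(ii)] Let $t_n\to\infty$ and $x_n/t_n\to v\in[-\infty,\infty]$. A subsequence of $\phi(t_n+\cdot,x_n+\cdot)$ converges locally uniformly to a finite energy solution $U$. If $|v|<1$, the first derivatives converge in $L^2_\loc(\R)$ at each time. Either $U$ is a vacuum, or else $|v|<1$, $\mu(\{v\})\geq E(U)$, and \eqref{coh} holds.
\end{enumerate}
\end{theorem}

For instance, any finite energy solution of the $\phi^4$ model converges to a vacuum along all but countably many rays $x=vt$.

\subsection{Obtained results: Soliton resolution}
The following is our main result.

\begin{theorem}\label{thm:main}
Let $1<p\leq\infty$. For every $W$ in a residual subset of $\WW_p$, the following holds. For every finite energy solution $\phi$ of \eqref{eq}, there are $N\geq0$, kinks $Q_1,\dots,Q_N$, velocities $-1<v_1\leq\dots\leq v_N<1$ and smooth functions $x_k(t)$ with
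\[
\dot x_k(t)\to v_k,\qquad x_{k+1}(t)-x_k(t)\to\infty,\qquad Q_k(+\infty)=Q_{k+1}(-\infty),
\]
such that
\begin{equation}\label{resolution}
\phi(t,x)=\phi(0,-\infty)+\sum_{k=1}^N\bigg[Q_k\bigg(\frac{x-x_k(t)}{\sqrt{1-v_k^2}}\bigg)-Q_k(-\infty)\bigg]+r(t,x),
\end{equation}
where, for every $c<1$,
\begin{equation}\label{remainder}
\|r(t)\|_{L^\infty(\R)}+\sup_{|x_0|\leq ct}\int_{|x-x_0|\leq1}(r_t^2+r_x^2)\,dx\longrightarrow0\qquad\text{as }t\to\infty .
\end{equation}
\end{theorem}

In particular, kinks and vacua are asymptotically stable in the energy space, whatever the spectrum of the linearized operator.

\begin{corollary}\label{cor}
Let $W$ be as in Theorem \ref{thm:main}, and let $M\in(0,\infty]$ be the least energy of a kink.
\begin{enumerate}
\item[(a)] If $\phi(0,\pm\infty)=Q(\pm\infty)$ for a kink $Q$, and $E(\phi)<E(Q)+2M$, then $N=1$, $Q_1$ is a translate of $Q$, and $1-v_1^2\geq E(Q)^2/E(\phi)^2$.
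\item[(b)] If $\phi(0,\pm\infty)=\omega$ and $E(\phi)<2M$, then $\|\phi(t)-\omega\|_{L^\infty}\to0$.
\end{enumerate}
\end{corollary}

The method also covers equations with an external potential, in the spirit of \cite{GHW,GP}:
\begin{equation}\label{eqV}
\phi_{tt}-\phi_{xx}+V(x)\phi+W'(\phi)=0 .
\end{equation}

\begin{theorem}\label{thm:V}
Let $Z=\{0\}$, $1<p\leq\infty$, and let $V\in C_c^\infty(\R)$ be real. For every $W$ in a residual subset of $\WW_p$, every solution of \eqref{eqV} with $\sup_{t\in\R}\int e\,dx<\infty$ satisfies
\[
\inf_Q\|\phi(t)-Q\|_{L^\infty(\R)}\to0\qquad\text{as }t\to\infty,
\]
where $Q$ ranges over the stationary solutions in $H^1$. If $-\partial_x^2+V+m_0^2$ is positive definite, all solutions with small data in $H^1\times L^2$ tend to $0$ in $L^\infty$.
\end{theorem}

\begin{remark}
Let us state what is not proved. The residual set is not explicit, and we do not decide whether it contains the $\phi^4$ potential. For $p=2$, the topology at the vacua is that of $C^{2,\gamma}$ for all $\gamma<1$; genericity in the $C^\infty$ topology is obtained only within $\WW_\infty$. We give no rate of decay and no scattering asymptotics for $r$. Some exceptional set is unavoidable, since $\WW_2$ and $\WW_3$ contain potentials equal to $1-\cos(\phi-\omega)$ near a vacuum, and these have breathers.
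\end{remark}

\subsection*{Plan of the article}
Section \ref{sec:stress} contains the convexity estimate and the proof of Theorem \ref{thm:velocity}. Section \ref{sec:rigid} classifies coherent solutions for generic $W$. The remaining results are deduced in Section \ref{sec:res}.

\subsection*{Notation}
The notation $A\lesssim B$ stands for $A\leq CB$. We set $\langle t\rangle=\sqrt{1+t^2}$, $\Box=\partial_t^2-\partial_x^2$ and $z=(t,x)$. The null coordinates are $\alpha=(t+x)/2$ and $\beta=(t-x)/2$, so that $\partial_\alpha=\partial_t+\partial_x$, $\partial_\beta=\partial_t-\partial_x$ and $\Box=\partial_\alpha\partial_\beta$. We fix a nonnegative $\rho\in C_c^\infty(\R^2)$ of integral one, supported in the unit disc, and put $\rho_\ell=\ell^{-2}\rho(\cdot/\ell)$.

\section{The stress potential}\label{sec:stress}

Throughout this section, $W$ is admissible and all solutions have energy at most $E$, where $E>0$. We write $W_n\to W$ if admissible potentials $W_n$ converge to $W$ in $C^2_\loc$ and satisfy {\bf H3} with the same constants. All constants below depend only on $E$ and $W$, and are uniform along such sequences.

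\subsection{Conservation laws}
We begin with some standard facts. A finite energy solution is a continuous distributional solution on $\R^2$ with $e\in L^\infty_tL^1_x$. Since $\sqrt{2W(\phi)}\,|\phi_x|\leq e$, assumption {\bf H2} shows that $|\phi|\lesssim1$ and that $\phi$ tends to vacua as $x\to\pm\infty$. By d'Alembert's formula, $(\phi,\phi_t)$ is continuous in time with values in $H^1_\loc\times L^2_\loc$, and finite energy data give rise to a unique global solution.

With $j:=-\phi_t\phi_x$ and $\sigma:=e-2W(\phi)$, we have
\begin{equation}\label{cons}
e_t+j_x=0,\qquad j_t+\sigma_x=0 .
\end{equation}
Since $|j|\leq e$, for every interval $I$,
\begin{equation}\label{speed}
\int_Ie(t,x)\,dx\leq\int_{\operatorname{dist}(x,I)\leq|t-s|}e(s,x)\,dx .
\end{equation}
Also $d(\phi)^2\lesssim W(\phi)$, so that Sobolev's inequality gives
\begin{equation}\label{sob}
d(\phi(t,x))^2\lesssim\int_{x-1}^{x+1}e(t,x')\,dx' .
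\end{equation}

By \eqref{cons}, there is a function $\Psi=\Psi_\phi$, the \emph{stress potential}, with
\[
\Psi(0)=0,\qquad\Psi_x=\int_{-\infty}^xe\,dx',\qquad\Psi_t=-\int_{-\infty}^xj\,dx' .
\]
It satisfies $|\Psi_t|,|\Psi_x|\leq E$ and $(\Psi_{tt},\Psi_{tx},\Psi_{xx})=(\sigma,-j,e)$. In null coordinates,
\begin{equation}\label{nullhess}
\Psi_{\alpha\alpha}=\phi_\alpha^2,\qquad\Psi_{\beta\beta}=\phi_\beta^2,\qquad\Psi_{\alpha\beta}=-2W(\phi).
\end{equation}
In particular, $\Psi$ is convex along every spacelike or null line.

\subsection{Convexity up to a sublinear error}

\begin{proposition}\label{prop:convex}
Let $\delta=\gamma/8$ and $L\geq1$. On every segment of length at most $L$, the function $\Psi$ exceeds the affine interpolant of its endpoint values by at most $CL^{1-\delta}$.
\end{proposition}

\begin{proof}
As $\Psi$ is Lipschitz, it suffices to consider a segment $z+s(1,v)$, $0\leq s\leq L$, with $|v|<1$ and $L\geq1$. Let $D=\partial_t+v\partial_x$.

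\subsubsection*{Step 1: a lower bound for the pressure}
A direct computation gives
\[
D^2\Psi=(\phi_x+v\phi_t)^2+(1-v^2)\mathcal L,\qquad\mathcal L:=\tfrac12(\phi_t^2-\phi_x^2)-W(\phi).
\]
Fix a smooth function $h$ equal to $d^2/4$ near $Z$. Then $|h(\phi)|\lesssim e$, and
\[
\mathcal L-\Box h(\phi)=\big(\tfrac12-h''(\phi)\big)(\phi_t^2-\phi_x^2)+h'(\phi)W'(\phi)-W(\phi).
\]
When $\phi=\omega+u$ with $u$ small, the right-hand side equals $\frac12uW'(\phi)-W(\phi)=O(|u|^{2+\gamma})$. Elsewhere it is $O(e)$. Therefore, in the sense of distributions,
\begin{equation}\label{pressure}
D^2\Psi\geq(1-v^2)\,\Box h(\phi)-C\,d(\phi)^\gamma e .
\end{equation}

\subsubsection*{Step 2: the contact point}
Set $\ell=L^{1/4}$ and $H=C_0L^{1-\delta}$, with $C_0\geq1$ to be chosen. Let $\Psi_\ell=\rho_\ell*\Psi$, so that $|\Psi_\ell-\Psi|\lesssim\ell$. Define
\[
G(s,y)=\Psi_\ell\big(z+s(1,v)+(0,y)\big)-a(s),
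\]
where $a$ is the affine function for which $G(0,0)=G(L,0)=0$. It is enough to show that $G(s,0)<H$ on $[0,L]$.

Suppose instead that $G(\cdot,0)$ has a maximum $H_*\geq H$ on $[0,L]$, attained at $s_*$. Maximize
\[
G(s,y)+\frac{H(s-s_*)^2}{2L^2}-\frac{E^2y^2}{H}\qquad\text{over }[0,L]\times\R .
\]
The maximum is at least $H_*$. Recall that $G(s,y)\leq G(s,0)+E|y|$. Hence the function is at most $3H/4$ when $s\in\{0,L\}$, and less than $H_*$ when $|y|\geq2H/E$. The maximum is therefore attained at an interior point with $|y|<2H/E$.

Let $z_0=(t_0,x_0)$ be the corresponding point of space-time. Taking the second derivative in $s$, and the second difference of step $10\ell$ in $y$, we find
\begin{equation}\label{contact}
D^2\Psi_\ell(z_0)\leq-\frac H{L^2},\qquad\int(10\ell-|y|)_+\,(\rho_\ell*e)(t_0,x_0+y)\,dy\leq\frac{200E^2\ell^2}H .
\end{equation}

\subsubsection*{Step 3: the solution is small near the contact point}
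Let $B$ be the disc of radius $\ell$ centered at $z_0$. By the second inequality in \eqref{contact}, there is $(t',x')\in B$ with $\int_{|x-x'|\leq5\ell}e(t',x)\,dx\lesssim\ell/H$. By \eqref{speed},
\[
\int_{|x-x_0|\leq2\ell}e(t,x)\,dx\lesssim\frac\ell H\qquad\text{for }|t-t_0|\leq\ell .
\]
Thus $\iint_Be\lesssim\ell^2/H$, and \eqref{sob} gives $d(\phi)^2\lesssim\ell/H\leq L^{-1/2}$ on $B$. Now convolve \eqref{pressure} with $\rho_\ell$, and let $\Box$ fall on $\rho_\ell$. This yields
\[
D^2\Psi_\ell(z_0)\geq-C\big(\ell^{-4}+\ell^{-2}L^{-\gamma/4}\big)\iint_Be\geq-\frac{C}{H}\,L^{-\gamma/4},
\]
with $C$ independent of $C_0$. Comparing with \eqref{contact}, we get $H^2\leq CL^{2-2\delta}$. This is false if $C_0$ is large.
\end{proof}

For $z,w\in\R^2$ with $|w|\leq3$, consider the slopes
\[
S(z,w,L):=\frac{\Psi(z+Lw)-\Psi(z)}L .
\]
Proposition \ref{prop:convex} gives $S(z,w,L)\leq S(z,w,L')+CL^{-\delta}$ when $1\leq L\leq L'\leq2L$. Summing over dyadic scales, we obtain
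\begin{equation}\label{slopes}
S(z,w,L)\leq S(z,w,L')+CL^{-\delta}\qquad\text{for all }1\leq L\leq L' .
\end{equation}
The slopes are bounded, so they converge as $L\to\infty$. Since $\Psi$ is Lipschitz, the limit
\[
\Psi^\infty(w):=\lim_{L\to\infty}\frac{\Psi(z+Lw)}L
\]
does not depend on $z$, and the convergence is locally uniform in $w\in\R^2$. The function $\Psi^\infty$ is positively homogeneous of degree one. By Proposition \ref{prop:convex}, it is convex. Differentiating twice in the space variable gives
\begin{equation}\label{measure}
|t|\,e(t,|t|y)\,dy\ \rightharpoonup\ \partial_y^2\Psi^\infty(\pm1,y)\qquad\text{as }t\to\pm\infty .
\end{equation}
By \eqref{speed}, the mass of these measures outside any neighborhood of $[-1,1]$ tends to zero. So \eqref{measure} holds against bounded continuous functions.

\subsection{Coherence and compactness}
For a solution $U$, put
\[
\Pi_U(v,L):=\frac{\Psi_U(L,vL)+\Psi_U(-L,-vL)-2\Psi_U(0)}L .
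\]
This measures the momentum transferred across the line $x=vt$. It is unchanged if an affine function is added to $\Psi_U$. We say that $U$ is \emph{coherent with velocity} $v\in[-1,1]$ if $\Pi_U(v,L)\to0$ as $L\to\infty$, that is, if
\[
\Psi_U^\infty(1,v)+\Psi_U^\infty(-1,-v)=0 .
\]
The left-hand side is always nonnegative, by convexity. Coherence is invariant under translations. By \eqref{slopes}, it implies
\begin{equation}\label{quant}
\Pi_U(v,L)\leq CL^{-\delta}\qquad\text{for all }L\geq1 .
\end{equation}

\begin{lemma}\label{lem:meaning}
Let $U$ be coherent with velocity $v$. If $|v|=1$, then $U$ is a vacuum. If $|v|<1$, then \eqref{coh} holds.
\end{lemma}

\begin{proof}
Let $v=1$, the case $v=-1$ being symmetric. On each line $\beta=\text{const}$, the function $\Psi_U$ is convex and has the same slope at both ends, so it is affine. By \eqref{nullhess}, $U_\alpha=0$, and hence $W'(U)=0$. Vacua are isolated zeros of $W'$, and $U$ is continuous and tends to a vacuum as $x\to\infty$. So $U$ is constant.

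Let $|v|<1$. The function $\Psi_U^\infty$ is subadditive, and it is linear on the line $\R(1,v)$. These two facts imply
\[
\Psi_U^\infty(t,x)=t\,\Psi_U^\infty(1,v)+\Psi_U^\infty(0,x-vt).
\]
Thus $\Psi_U^\infty$ is linear on each side of that line, and \eqref{coh} follows from \eqref{measure}.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $W_n\to W$ and $v_n\to v\in[-1,1]$. Let $U_n$ be solutions for $W_n$ of energy at most $E$, such that
\[
\limsup_{n\to\infty}\Pi_{U_n}(v_n,L)\leq CL^{-\delta}\qquad\text{for every }L\geq1 .
\]
Then a subsequence converges locally uniformly to a solution $U$ for $W$, of energy at most $E$, which is coherent with velocity $v$. If $|v|<1$, the first derivatives converge in $L^2_\loc(\R)$ at each time.
\end{lemma}

By \eqref{quant}, the hypothesis holds if each $U_n$ is coherent with velocity $v_n$.

\begin{proof}
The energy bound makes the $U_n$ bounded and equicontinuous. Along a subsequence, $U_n\to U$ and $\Psi_{U_n}\to\widetilde\Psi$ locally uniformly, and $\nabla U_n\rightharpoonup\nabla U$ in $L^2_\loc(\R^2)$. The limit $U$ is a solution of energy at most $E$. By \eqref{nullhess} and weak lower semicontinuity,
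\[
\widetilde\Psi-\Psi_U=a(\alpha)+b(\beta)
\]
with $a$ and $b$ convex. Here $a''$ is the distributional limit of $|\partial_\alpha(U_n-U)|^2$, and $b''$ is that of $|\partial_\beta(U_n-U)|^2$.

Let $P(L)$ be defined like $\Pi_U(v,L)$, with $a+b$ in place of $\Psi_U$. It is nonnegative and nondecreasing, and the hypothesis gives
\[
\Pi_U(v,L)+P(L)\leq CL^{-\delta}.
\]
The first term has a nonnegative limit as $L\to\infty$. Hence $U$ is coherent and $P\equiv0$.

If $|v|<1$, both $\alpha$ and $\beta$ range over $\R$ on the line $x=vt$, so $a''=b''=0$. Then $\nabla U_n\to\nabla U$ in $L^2_\loc(\R^2)$. Since $\partial_\alpha\partial_\beta(U_n-U)\to0$ locally uniformly, integration along characteristics gives convergence at each time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:velocity}}\label{sec:proofvel}
Part (i) is \eqref{measure}. For part (ii), let $U_n=\phi(z_n+\cdot)$, with $z_n=(t_n,x_n)$ and $v_n=x_n/t_n$. If $|v|>1$, every limit is a vacuum, by \eqref{speed} and \eqref{sob}.

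Suppose that $|v|\leq1$. Apply \eqref{slopes} at $z_n$, with $w=\pm(1,v_n)$ and $L'=t_n$. For large $n$,
\[
\Pi_{U_n}(v_n,L)\leq\frac{\Psi(2z_n)-2\Psi(z_n)+\Psi(0)}{t_n}+CL^{-\delta}.
\]
The fraction tends to $\Psi^\infty(2,2v)-2\Psi^\infty(1,v)=0$. So Lemmas \ref{lem:compact} and \ref{lem:meaning} apply. Finally, for every $\epsilon>0$,
\[
\mu([v-\epsilon,v+\epsilon])\geq\limsup_{n\to\infty}\int_{|x-vt_n|\leq\epsilon t_n}e(t_n,x)\,dx\geq E(U).
\]
This completes the proof. \qed

\section{Rigidity of coherent solutions}\label{sec:rigid}

The goal of this section is the following statement.

\begin{theorem}\label{thm:rigid}
For every $W$ in a residual subset of $\WW_p$, every solution which is coherent with velocity $v$ satisfies $U_t+vU_x=0$. It is therefore a vacuum or a kink traveling with velocity $v$.
\end{theorem}

Lemma \ref{lem:compact} will allow us to work with special potentials. Until Section \ref{sec:baire}, we assume that $W$ is admissible and \emph{exactly quadratic near $Z$}, meaning that $W(\omega+u)=\frac12m_\omega^2u^2$ for small $u$. We let $U$ be coherent with velocity $v$, where $|v|<1$.

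By \eqref{coh}, \eqref{speed} and \eqref{sob}, for all $\epsilon,\eta>0$ there is $X$ such that
\begin{equation}\label{outside}
d(U(t,x))<\eta\qquad\text{whenever }|x-vt|>X+\epsilon|t| .
\end{equation}
For small $\eta$, in each of these two connected regions, $U$ stays near a single vacuum $\omega$, and $U-\omega$ solves the linear Klein--Gordon equation.

\subsection{Regularity}
We use Duhamel's formula from both ends of time, as in \cite{Tao}, and a splitting into incoming and outgoing waves, as in \cite{Enss}.

\begin{lemma}\label{lem:reg}
Fix $c\in(|v|,1)$.
\begin{enumerate}
\item[(a)] There is $R$ such that $U$ is smooth in $\{|x|>R+2+c\langle t\rangle\}$.
\item[(b)] If $W\in C^{K,1}_\loc$ with $K\geq1$, then $U\in C^{K,1}_\loc(\R^2)$. Given a bounded open interval $I$, the function $\beta\mapsto\int_{-A}^AW'(U(\alpha,\beta))\,d\alpha$ is smooth on $I$ for all large $A$.
\end{enumerate}
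\end{lemma}

\begin{proof}
(a) We treat the region on the right. Choose $R$ so that $(\Box+m^2)(U-\omega)=0$ for $x>R+c\langle t\rangle$, where $m=m_\omega$. Let $\chi$ be smooth, supported in $(0,\infty)$ and equal to $1$ on $[1,\infty)$. Put
\[
u=\chi(x-R-c\langle t\rangle)(U-\omega),\qquad F=(\Box+m^2)u .
\]
Then $F$ is supported in $\{0\leq x-R-c\langle t\rangle\leq1\}$ and belongs to $L^\infty_t(L^1_x\cap L^2_x)$. With $\Lambda=\sqrt{m^2-\partial_x^2}$, the function $w=u_t-i\Lambda u$ solves $w_t+i\Lambda w=F$. By \eqref{coh}, $\|w(t)\|_{L^2}\to0$ as $t\to\pm\infty$. Therefore
\[
w(t)=-\int_t^\infty e^{i(s-t)\Lambda}F(s)\,ds=\int_{-\infty}^te^{i(s-t)\Lambda}F(s)\,ds
\]
as improper integrals in $L^2$.

Let $P_\lambda^\pm$ be a smooth dyadic projection onto frequencies $\pm\xi\sim\lambda$. We use the first formula for $P_\lambda^+w$ and the second for $P_\lambda^-w$. In both cases the kernel is an oscillatory integral with phase
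\[
\Phi(\xi)=(x-x')\xi+(s-t)\sqrt{m^2+\xi^2},\qquad\text{where }(s-t)\xi\geq0 .
\]
If $x>R+2+c\langle t\rangle$ and $(s,x')\in\operatorname{supp}F$, then $x-x'\geq1-c|s-t|$. For large $\lambda$, it follows that
\[
\Phi'\geq1+\tfrac{1-c}2|s-t|,\qquad|\Phi^{(k)}|\lesssim_k|s-t|\lambda^{1-k}\quad(k\geq2).
\]
Repeated integration by parts bounds the kernel by $C_n\lambda^{-n}\langle s-t\rangle^{-n}$ for every $n$. The same holds after applying $\Lambda^{-1}$ or derivatives in $x$. Summing over $\lambda$, we find that all $x$-derivatives of $u$ and $u_t$ are bounded in the region considered. The equation gives the time derivatives.

(b) If $\beta\in I$ and $A$ is large, the points with null coordinates $(\pm A,\beta)$ lie in the regions of part (a). We have
\[
U_\beta(\alpha,\beta)=U_\beta(-A,\beta)-\int_{-A}^\alpha W'(U(\alpha',\beta))\,d\alpha',
\]
and a symmetric formula for $U_\alpha$. Hence $U$ is locally Lipschitz. If $U\in C^{k-1,1}_\loc$ with $k\leq K$, then $W'(U)\in C^{k-1,1}_\loc$, and the two formulas give $U\in C^{k,1}_\loc$. The last claim follows by taking $\alpha=A$.
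\end{proof}

\subsection{Emission of singularities}
Let $Y\subset\R\setminus Z$ be compact. We say that $W$ is \emph{rough on $Y$} if, for some odd $K\geq3$, we have $W\in C^{K,1}_\loc$ and
\begin{equation}\label{rough}
W^{(K+1)}-\sum_{i\geq1}c_i\mathbf 1_{(y_i,\infty)}\quad\text{is locally Lipschitz},
\end{equation}
where $(y_i)$ is a dense sequence in $Y$, $c_i>0$ and $\sum c_i<\infty$.

\begin{proposition}\label{prop:emission}
If $W$ is rough on $Y$, then $|U_t|\leq|U_x|$ at every point where $U$ belongs to the interior of $Y$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reg}, $U\in C^{K,1}_\loc$.

\subsubsection*{Step 1: the level sets $\{U=y_i\}$ are not tangent to light rays}
Suppose that $U=y_i$, $U_\alpha=0$ and $U_\beta\neq0$ at a point with null coordinates $(a,b)$. Take $A>|a|$ so large that $\int_{-A}^AW'(U)\,d\alpha$ is smooth near $\beta=b$, and differentiate this integral $K$ times. All terms produced by the chain rule are Lipschitz, except $W^{(K+1)}(U)U_\beta^K$. By \eqref{rough}, the function
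\[
J(\beta):=\sum_kc_k\int_{-A}^A\theta_k(\alpha,\beta)\,d\alpha,\qquad\theta_k:=\mathbf 1_{\{U>y_k\}}U_\beta^K,
\]
agrees almost everywhere near $b$ with a Lipschitz function.

For a smooth nondecreasing function $\zeta$ with values in $[0,1]$, we have
\[
\partial_\beta\big(\zeta(U)U_\beta^K\big)=\zeta'(U)U_\beta^{K+1}+K\zeta(U)U_\beta^{K-1}U_{\beta\beta}\geq-C,
\]
because $K+1$ is even. Letting $\zeta$ tend pointwise to $\mathbf 1_{(y_k,\infty)}$, we obtain
\[
\theta_k(\alpha,b+\epsilon)-\theta_k(\alpha,b-\epsilon)\geq-2C\epsilon\qquad\text{for all $k$ and }|\alpha|\leq A .
\]
This is the reason why no cancellation can occur.

On the other hand, Taylor's formula gives
\[
U(\alpha,b\pm\epsilon)-y_i=\pm\epsilon\,U_\beta(a,b)+O(|\alpha-a|^2+\epsilon^2).
\]
If $\kappa$ and $\epsilon$ are small and $|\alpha-a|\leq\kappa\sqrt\epsilon$, this has the sign of $\pm U_\beta(a,b)$. Since $K$ is odd, for either sign of $U_\beta(a,b)$ we get
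\[
\theta_i(\alpha,b+\epsilon)-\theta_i(\alpha,b-\epsilon)\geq\tfrac12|U_\beta(a,b)|^K
\]
for these $\alpha$. Hence $J(b+\epsilon)-J(b-\epsilon)\geq c'\sqrt\epsilon-C'\epsilon$ for all small $\epsilon$, with $c'>0$. This is a contradiction.

The roles of $\alpha$ and $\beta$ can be exchanged. We conclude that on $\{U=y_i\}$, the equality $|U_t|=|U_x|$ holds only where $\nabla U=0$.

\subsubsection*{Step 2: conclusion}
Let $O=\{|U_x|<|U_t|\}$. If the proposition fails, there is a closed disc $B\subset O$ such that $U(B)$ is a nontrivial interval contained in $Y$. Let $\Gamma$ be the set of $(t,x)$ such that $U(t,x)\in Y$ and $|t-t'|\leq|x-x'|$ for some $(t',x')\in B$. By \eqref{outside}, $\Gamma$ is compact. By Sard's theorem, $U(\Gamma\cap\{\nabla U=0\})$ is a compact null set. We can therefore pick $y_i\in U(B)$ outside this set.

Start from a point of $B$ where $U=y_i$, and follow the level curve to the right. It is the graph $t=T(x)$ of the maximal solution of $T'=-U_x/U_t$ in $O$. As $|T'|<1$, the graph stays in $\Gamma$. It thus ends at a point of $\Gamma\cap\partial O$. At that point $U=y_i$, $|U_t|=|U_x|$ and $\nabla U\neq0$, which contradicts Step 1.
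\end{proof}

\subsection{A Liouville theorem}
We will use Bernstein's theorem in two variables \cite[Chapter 4]{Bochner}. It states that a smooth function $u$ on a quadrant $\{a>a_0,\ b>b_0\}$, with $(-\partial_a)^k(-\partial_b)^lu\geq0$ for all $k,l\geq0$, has the form $\int\exp(-\xi a-\eta b)\,d\nu(\xi,\eta)$ for a positive measure $\nu$ on $[0,\infty)^2$. Recall also that a measure is determined by its Laplace transform on any quadrant.

\begin{proposition}\label{prop:liouville}
If $W$ is smooth and $|U_t|\leq|U_x|$ on $\R^2$, then $U_t+vU_x=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reg}, $U$ is smooth. Let $\omega=U(0,+\infty)$, $m=m_\omega$ and $u=U-\omega$. By \eqref{outside}, there are numbers $X_\epsilon$ such that $(\Box+m^2)u=0$ in
\[
\Omega:=\bigcup_{0<\epsilon<1-|v|}\{x-vt>X_\epsilon+\epsilon|t|\}.
\]
Let $\KK=\{x\geq|t|\}$. For each $z\in\Omega$, the wedge $z+\KK$ is contained in $\Omega$, and $u$ tends to zero at infinity in this wedge.

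\subsubsection*{Step 1: $u$ has a sign in each wedge}
Suppose that $u(t,\cdot)$ has a positive local maximum at a point of $\Omega$. There $u_x=0$, hence also $u_t=0$. Divide $|u_t|\leq|u_x|$ by the distance to this point, and approach it along each coordinate axis. We get $|u_{tt}|\leq|u_{tx}|\leq|u_{xx}|$. Since $u_{xx}\leq0$, it follows that $m^2u=u_{xx}-u_{tt}\leq0$, a contradiction. Negative local minima are excluded in the same way.

As $u\to0$ when $x\to\infty$, we deduce that $uu_x\leq0$ in $\Omega$. Together with $|u_t|\leq|u_x|$, this shows that $u^2$ is nonincreasing in every direction belonging to $\KK$. So $u$ does not change sign in $z+\KK$.

\subsubsection*{Step 2: a representation formula}
Suppose that $u\geq0$ in $z+\KK$. In the coordinates $a=(x+t)/2$, $b=(x-t)/2$, the wedge is a quadrant and the equation reads $u_{ab}=m^2u$.

Let $g\geq0$ be a solution on a quadrant, all of whose derivatives tend to zero at infinity. Then
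\[
-g_a=m^2\int_b^\infty g\,db'\geq0,\qquad-g_b=m^2\int_a^\infty g\,da'\geq0,
\]
and these two functions have the same properties as $g$. By induction, $(-\partial_a)^k(-\partial_b)^lg\geq0$ for all $k,l$. This applies to $g=\rho_\ell*u$ on a slightly smaller quadrant. Letting $\ell\to0$, we get the same inequalities for $u$.

Hence $u$ is the Laplace transform of a positive measure. By the equation, this measure is carried by $\{\xi\eta=m^2\}$. Parametrizing the hyperbola by a velocity, we find
\begin{equation}\label{laplace}
u(t,x)=\pm\int_{(-1,1)}\exp\Big(-m\frac{x-v't}{\sqrt{1-v'^2}}\Big)\,d\nu(v'),\qquad\nu\geq0,
\end{equation}
in the interior of each wedge, the sign being that of $u$. Any two wedges contain a common one. So $\pm\nu$ does not depend on the wedge, and \eqref{laplace} holds throughout $\Omega$.

\subsubsection*{Step 3: conclusion}
The function $u$ is bounded on the curve $x=vt+X_\epsilon+1+\epsilon|t|$. Letting $t\to\pm\infty$ in \eqref{laplace} and using Fatou's lemma, we see that $\nu$ is carried by $[v-\epsilon,v+\epsilon]$. Since $\epsilon$ is arbitrary, $w:=U_t+vU_x$ vanishes in $\Omega$.

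Now $w_{xx}-w_{tt}=W''(U)w$ on $\R^2$, which is a linear wave equation with $x$ as the evolution variable. For any $z\in\R^2$, the cross section $(z+\KK)\cap\{x=X\}$ lies in $\Omega$ when $X$ is large. By uniqueness in domains of dependence, $w(z)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}\label{sec:baire}
Call an admissible potential \emph{$n$-bad} if it has a solution $U$, coherent with some velocity $v$, such that
\begin{equation}\label{bad}
E(U)\leq n,\qquad\max_{|t|\leq1}|U(t,vt)-U(0,0)|\geq1/n .
\end{equation}
In that case $|v|<1$, by Lemma \ref{lem:meaning}. By Lemma \ref{lem:compact}, if $W_k\to W$ and each $W_k$ is $n$-bad, then so is $W$. In particular, the set $\mathcal B_n$ of $n$-bad elements of $\WW_p$ is closed. By translation invariance, the conclusion of the theorem holds outside $\bigcup_n\mathcal B_n$. It remains to show that each $\mathcal B_n$ has empty interior.

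\subsubsection*{Step 1: reduction to exactly quadratic wells}
Let $\chi_0\in C_c^\infty(\R;[0,1])$ be equal to $1$ near $0$. Given $W\in\WW_p$, multiply $W(\omega+u)-\frac12m_\omega^2u^2$ by $1-\chi_0(u/\eta)$ near each vacuum. The new potential belongs to $\WW_p$ and is exactly quadratic near $Z$. For $q<q'<p$, the change is $O(\eta^{q'-q})$ in the seminorms \eqref{seminorms}. So such potentials are dense.

Suppose that $\mathcal B_n$ has nonempty interior. Then it contains a neighborhood $\mathcal O$ of a smooth potential $W_0$ which is exactly quadratic near $Z$. We may assume that $\mathcal O$ is defined by strict bounds on finitely many seminorms of $W-W_0$. These involve derivatives of order at most $K$, for some odd $K\geq3$.

\subsubsection*{Step 2: rough perturbations}
For large $k$, let $Y_k=\{|y|\leq k,\ d(y)\geq1/k\}$. Pick a dense sequence $(y_i)$ in $Y_k$, and a nonnegative $\chi\in C_c^\infty(\R\setminus Z)$ equal to $1$ near $Y_k$. Set
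\[
g_k(y)=\kappa_k\,\chi(y)\sum_{i\geq1}2^{-i}(y-y_i)_+^{K+1},\qquad W_k=W_0+g_k .
\]
Then $W_k$ is admissible, exactly quadratic near $Z$, and rough on $Y_k$. Choose $\kappa_k>0$ so small that $g_k$ satisfies the bounds defining $\mathcal O$, and $\|g_k\|_{C^3}\leq1/k$.

The function $g_k$ is nonnegative and belongs to $C_c^K(\R\setminus Z)$. Mollifying it gives potentials in $\mathcal O\subset\mathcal B_n$ which converge to $W_k$. Hence $W_k$ is $n$-bad. Let $U_k$ be a corresponding solution, with velocity $v_k$.

\subsubsection*{Step 3: passage to the limit}
We have $W_k\to W_0$. By Lemma \ref{lem:compact}, along a subsequence $v_k\to v$ and $U_k\to U$ locally uniformly. The limit is a solution for $W_0$, is coherent with velocity $v$, and satisfies \eqref{bad}. In particular $|v|<1$.

Let $f$ be a smooth convex function with $f''$ compactly supported in $\R\setminus Z$. For large $k$, Proposition \ref{prop:emission} gives
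\[
\Box f(U_k)+f'(U_k)W_k'(U_k)=f''(U_k)\big((\partial_tU_k)^2-(\partial_xU_k)^2\big)\leq0 .
\]
The left-hand side passes to the limit in distributions. Since $U$ is smooth by Lemma \ref{lem:reg}, we get $|U_t|\leq|U_x|$ wherever $U\notin Z$. On the open set $\{|U_t|>|U_x|\}$, the function $U$ thus takes its values in the finite set $Z$, so this open set is empty. Proposition \ref{prop:liouville} now gives $U_t+vU_x=0$, contradicting \eqref{bad}. \qed

\section{Soliton resolution}\label{sec:res}

\subsection{Proof of Theorem \ref{thm:main}}
Let $W$ be as in Theorem \ref{thm:rigid}, and let $t_n\to\infty$ and $x_n\in\R$. Combining that theorem with Section \ref{sec:proofvel}, we obtain the following alternative along a subsequence. The translates $\phi(t_n+\cdot,x_n+\cdot)$ converge locally uniformly either to a vacuum, or to a kink traveling with velocity $v=\lim x_n/t_n\in(-1,1)$. In the second case, $v$ is an atom of $\mu$.

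\subsubsection*{Step 1: the trajectories}
Let $Z'$ be the set of midpoints between adjacent vacua. Put $\widetilde\phi=\rho*\phi$ and $\Sigma=\{\widetilde\phi\in Z'\}$. The convergence above implies $C^1_\loc$ convergence of the translates of $\widetilde\phi$. A mollified traveling kink has a nonvanishing $x$-derivative, and meets $Z'$ exactly once at each time.

If $(t_n,x_n)\in\Sigma$, the limit cannot be a vacuum. Hence there is $T$ such that $\widetilde\phi_x\neq0$ on $\Sigma\cap\{t\geq T\}$. By \eqref{speed} and \eqref{sob}, $\Sigma$ is bounded on bounded time intervals. The implicit function theorem shows that $\Sigma\cap\{t\geq T\}$ is a finite union of smooth graphs $x_1(t)<\dots<x_N(t)$.

Moreover $x_{k+1}-x_k\to\infty$. Otherwise, a limiting mollified kink would meet $Z'$ twice at the same time, or its $x$-derivative would vanish.

\subsubsection*{Step 2: velocities and profiles}
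The limit points of $x_k(t)/t$ form an interval, and each of them is an atom of $\mu$ in $(-1,1)$. There are only countably many atoms, so $x_k(t)/t$ has a limit $v_k\in(-1,1)$.

The value of $\widetilde\phi$ and the sign of $\widetilde\phi_x$ are constant along the $k$-th graph. They determine the limiting kink up to translation. The translation is fixed by the value of its mollification at the origin. So all subsequential limits coincide, and there is a kink $Q_k$ with
\[
\phi(t+s,x_k(t)+y)\longrightarrow Q_k\bigg(\frac{y-v_ks}{\sqrt{1-v_k^2}}\bigg)\qquad\text{as }t\to\infty,
\]
locally uniformly in $(s,y)$. It follows that $\dot x_k=-\widetilde\phi_t/\widetilde\phi_x\to v_k$.

\subsubsection*{Step 3: the remainder}
The graphs divide $\{t\geq T\}$ into $N+1$ regions. In each of them, $\widetilde\phi$ stays in one component of $\R\setminus Z'$, and this component contains exactly one vacuum. Call these vacua $\omega_0,\dots,\omega_N$. Then $\omega_0=\phi(0,-\infty)$, and $Q_k$ joins $\omega_{k-1}$ to $\omega_k$.

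Take any $t_n\to\infty$ and $y_n\in\R$, and pass to a subsequence. If $y_n-x_k(t_n)$ is bounded for some $k$, Step 2 identifies the limit of $\phi(t_n+\cdot,y_n+\cdot)$. Otherwise, the points $(t_n,y_n)$ lie in one region, and their distance to $\Sigma$ tends to infinity. The limit then cannot be a kink, so it is the vacuum of that region.

In both cases, the translates of $\phi$ and those of the explicit part of \eqref{resolution} have the same limit. If $|y_n|\leq ct_n$, their first derivatives also converge in $L^2_\loc$, by Theorem \ref{thm:velocity}. This proves \eqref{remainder}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The kinks separate, so Step 2 gives
\[
E(\phi)\geq\sum_{k=1}^N\frac{E(Q_k)}{\sqrt{1-v_k^2}} .
\]
The kinks form a chain from $\phi(0,-\infty)$ to $\phi(0,+\infty)$. In case (a), this chain consists of a translate of $Q$ and an even number of other kinks. In case (b), $N$ is even. The energy bounds give the claims.
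\end{proof}

\subsection{Proof of Theorem \ref{thm:V}}
Let $\operatorname{supp}V\subset(-R,R)$. We consider solutions of \eqref{eqV} with $\sup_t\int e\,dx\leq E$, and use this bound in place of the conserved energy.

\subsubsection*{Step 1: convexity in half-planes}
The laws \eqref{cons} hold for $|x|\geq R$. On $\{x\geq R\}$, define $\Psi^+$ by
\[
\Psi^+_x=-\int_x^\infty e\,dx',\qquad\Psi^+_t=\int_x^\infty j\,dx' .
\]
On $\{x\leq-R\}$, define $\Psi^-$ as in Section \ref{sec:stress}. Both functions are Lipschitz and satisfy \eqref{nullhess}.

The proof of Proposition \ref{prop:convex} can be carried out in the strip $|y|\leq2H/E$. It therefore uses the equation only within distance $O(L^{1-\delta})$ of the segment. Any segment in one of the half-planes can be translated by that distance away from the boundary, which changes the values of $\Psi^\pm$ by $O(L^{1-\delta})$. So Proposition \ref{prop:convex} and \eqref{slopes} hold in each closed half-plane. The rescaled limits of $\Psi^\pm$ exist, and are convex and homogeneous on $\{\pm x\geq0\}$.

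\subsubsection*{Step 2: limits far from the origin}
Let $t_n\to\infty$ and, say, $x_n\to+\infty$. Every limit of the corresponding translates solves \eqref{eq}. Apply the argument of Section \ref{sec:proofvel} to $\Psi^+$, along the ray from $(0,R)$ through $(t_n,x_n)$. The proof of Lemma \ref{lem:compact} uses the equation for $U_n$ only on compact sets, so the limit is coherent. There are no kinks when $Z=\{0\}$. Hence, for $W$ as in Theorem \ref{thm:rigid}, the limit is $0$.

\subsubsection*{Step 3: limits near the origin}
Call a solution $U$ of \eqref{eqV} \emph{pinned} if, for both signs,
\[
\Psi_U^\pm(L,\pm R)+\Psi_U^\pm(-L,\pm R)-2\Psi_U^\pm(0,\pm R)=o(L).
\]
Apply Section \ref{sec:proofvel} and Lemma \ref{lem:compact} in each half-plane, along the lines $x=\pm R$. They show that every limit of $\phi(t_n+\cdot,\cdot)$ with $t_n\to\infty$ is pinned, and that limits of pinned solutions are pinned when $W_n\to W$. The subadditivity argument of Lemma \ref{lem:meaning} shows that the rescaled limits of $\Psi_U^\pm$ are linear. So pinned solutions satisfy \eqref{coh} with $v=0$.

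Section \ref{sec:rigid} now applies to pinned solutions, with $v=0$ and with the exterior regions chosen disjoint from $\{|x|\leq R\}$. The potential $V$ enters in three places.
\begin{itemize}
\item In Lemma \ref{lem:reg}(b) and Proposition \ref{prop:emission}, the integrand $W'(U)$ becomes $W'(U)+VU$. The new term is as regular as $U$, so its $K$-th derivative is Lipschitz.
\item In Proposition \ref{prop:liouville}, $w=U_t$ solves $w_{xx}-w_{tt}=(W''(U)+V)w$.
\item In Section \ref{sec:baire}, the additional term $f'(U_k)VU_k$ passes to the limit.
\end{itemize}
We conclude that for $W$ in a residual set, all pinned solutions are stationary.

\subsubsection*{Step 4: conclusion}
Take $W$ in both residual sets. Every sequence $t_n\to\infty$ has a subsequence along which $\phi(t_n)$ converges locally uniformly to a stationary solution $Q\in H^1$. By Step 2, the convergence is uniform on $\R$. This is the first assertion.

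Suppose finally that $-\partial_x^2+V+m_0^2$ is positive definite. The conserved energy $\int(e+\frac12V\phi^2)\,dx$ is then coercive near $0$, so small solutions stay small in $H^1\times L^2$ for all $t\in\R$. A small stationary solution satisfies
\[
\|Q\|_{H^1}^2\lesssim\int|Q\,\mathcal N_0(Q)|\,dx\lesssim\|Q\|_{H^1}^{2+\gamma},
\]
and therefore vanishes. \qed

\begin{thebibliography}{99}

\bibitem{BMW} {\sc B.~Birnir, H.~P. McKean, and A.~Weinstein}, {\em The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math., 47 (1994), pp.~1043--1051.

\bibitem{Bochner} {\sc S.~Bochner}, {\em Harmonic Analysis and the Theory of Probability}, University of California Press, 1955.

\bibitem{CDKP} {\sc G.~Chen, G.~Y. Diebou, A.~Kairzhan, and F.~Pusateri}, {\em Global dynamics for the 1d quartic Klein--Gordon equation with an internal mode}, arXiv:2610.06456.

\bibitem{CLL} {\sc G.~Chen, J.~Liu, and B.~Lu}, {\em Long-time asymptotics and stability for the sine-Gordon equation}, arXiv:2009.04260.

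\bibitem{CL} {\sc G.~Chen and J.~L\"uhrmann}, {\em Asymptotic stability of the sine-Gordon kink}, preprint (2024).

\bibitem{CMY} {\sc R.~C\^ote, Y.~Martel, and X.~Yuan}, {\em Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation}, Arch. Ration. Mech. Anal., 239 (2021), pp.~1837--1874.

\bibitem{DM} {\sc J.-M. Delort and N.~Masmoudi}, {\em Long-Time Dispersive Estimates for Perturbations of a Kink Solution of One-Dimensional Cubic Wave Equations}, Mem. Eur. Math. Soc., 1 (2022).

\bibitem{Denzler} {\sc J.~Denzler}, {\em Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys., 158 (1993), pp.~397--430.

\bibitem{Der} {\sc J.~Derezi\'nski}, {\em Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math., 138 (1993), pp.~427--476.

\bibitem{DKM} {\sc T.~Duyckaerts, C.~Kenig, and F.~Merle}, {\em Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math., 1 (2013), pp.~75--144.

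\bibitem{Enss} {\sc V.~Enss}, {\em Asymptotic completeness for quantum mechanical potential scattering. I}, Comm. Math. Phys., 61 (1978), pp.~285--291.

\bibitem{GHW} {\sc P.~Germain, Z.~Hani, and S.~Walsh}, {\em Nonlinear resonances with a potential: multilinear estimates and an application to NLS}, Int. Math. Res. Not., (2015), pp.~8484--8544.

\bibitem{GP} {\sc P.~Germain and F.~Pusateri}, {\em Quadratic Klein--Gordon equations with a potential in one dimension}, Forum Math. Pi, 10 (2022), e17.

\bibitem{GGSZ} {\sc O.~M.~L. Gomide, M.~Guardia, T.~M. Seara, and C.~Zeng}, {\em On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting}, arXiv:2107.14566.

\bibitem{Graf} {\sc G.~M. Graf}, {\em Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys., 132 (1990), pp.~73--101.

\bibitem{JKL} {\sc J.~Jendrej, M.~Kowalczyk, and A.~Lawrie}, {\em Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line}, Duke Math. J., 171 (2022), pp.~3643--3705.

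\bibitem{Komech} {\sc A.~I. Komech}, {\em Attractors of nonlinear Hamiltonian PDEs}, arXiv:1409.2009.

\bibitem{KomKom} {\sc A.~I. Komech and A.~A. Komech}, {\em Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal., 185 (2007), pp.~105--142.

\bibitem{KK} {\sc E.~Kopylova and A.~I. Komech}, {\em On asymptotic stability of moving kink for relativistic Ginzburg--Landau equation}, Comm. Math. Phys., 302 (2011), pp.~225--252.

\bibitem{KMM} {\sc M.~Kowalczyk, Y.~Martel, and C.~Mu\~noz}, {\em Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc., 30 (2017), pp.~769--798.

\bibitem{KMMV} {\sc M.~Kowalczyk, Y.~Martel, C.~Mu\~noz, and H.~Van Den Bosch}, {\em A sufficient condition for asymptotic stability of kinks in general $(1+1)$-scalar field models}, Ann. PDE, 7 (2021), paper 10.

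\bibitem{LS} {\sc J.~L\"uhrmann and W.~Schlag}, {\em Asymptotic stability of the sine-Gordon kink under odd perturbations}, Duke Math. J., 172 (2023), pp.~2715--2820.

\bibitem{PS} {\sc F.~Pusateri and A.~Soffer}, {\em Bilinear estimates in the presence of a large potential and a critical NLS in 3d}, arXiv:2003.00312.

\bibitem{Smyrnelis} {\sc P.~Smyrnelis}, {\em Gradient estimates for semilinear elliptic systems and other related results}, Proc. Roy. Soc. Edinburgh Sect. A, 145 (2015), pp.~1313--1330.

\bibitem{SW} {\sc A.~Soffer and M.~I. Weinstein}, {\em Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math., 136 (1999), pp.~9--74.

\bibitem{Tao} {\sc T.~Tao}, {\em A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ., 4 (2007), pp.~1--53.

\end{thebibliography}

\end{document}
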